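\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{stm}{Statement}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPS}{\mathrm{OPS}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{Classical solutions to first order mean field games and their master equation with singular attractive couplings}
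\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth solutions of first order mean field games whose coupling is singular and has the sign opposite to Lasry--Lions monotonicity. In every dimension the coupling may have arbitrarily small smoothing order, so that all attractive Riesz interactions between the Coulomb and the local one are included. In dimension one the coupling may be purely local. For every smooth positive density, a smooth equilibrium exists for all horizons in $[0,s]$ outside a set of measure $O(s^n)$, for every $n$. The equilibrium is locally unique, and its value is differentiable in the sense of Whitney and solves the master equation. An example shows that some horizons have to be excluded. The obstacle is a quasilinear small divisor problem, which we treat by reducing the linearized system to a unitary operator whose eigenvalues turn monotonically with the horizon.
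\end{abstract}

\tableofcontents

\section{Introduction}

The value of a deterministic mean field game (MFG) on the torus $\T^d$, as a function of the horizon $s$, the position $q$ of a player and the distribution $\mu$ of the crowd, is expected to solve the \emph{master equation}
\begin{equation}\label{eq:ME}
\left\{\begin{aligned}
&\partial_s u+\int_{\T^d}\nabla_\mu u(s,q,\mu)(x)\cdot\nabla_pH(x,\nabla_qu(s,x,\mu))\,\mu(dx)+H(q,\nabla_qu)+F(q,\mu)=0,\\
&u(0,q,\mu)=g(q,\mu).
\end{aligned}\right.
\end{equation}
Its characteristics are the solutions of the \emph{first order MFG system} \cite{LL,HMC,CDLL}
\begin{align}
\partial_tU+H(q,\nabla_qU)+F(q,\sigma_t)&=0 &&\text{in }(0,s)\times\T^d,\label{eq:1}\\
\partial_t\sigma_t+\dv(\sigma_t\nabla_pH(q,\nabla_qU))&=0 &&\text{in }(0,s)\times\T^d,\label{eq:2}\\
U(0,\cdot)&=g(\cdot,\sigma_0),\label{eq:3}\\
\sigma_s&=\mu.\label{eq:4}
\end{align}
We use the direction of time of \cite{GS,May}, in which $F$ is a running reward. Our aim is to solve both problems when $F$ is neither regularizing nor monotone.

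Gangbo and \'Swi\k{e}ch \cite{GS} solved \eqref{eq:ME} for short times and the quadratic Hamiltonian. Mayorga \cite{May} showed that for short times neither monotonicity, nor convexity, nor a potential structure is needed; see \cite{MZZ} for a recent general local theory. Global results hold under displacement convexity \cite{GM} and, in a weak sense, under Lasry--Lions monotonicity \cite{CS}. In all these works $F(\cdot,\mu)$ is regular even when $\mu$ is a Dirac mass. This rules out local couplings such as $\mu(q)^\theta$, and also Coulomb and Riesz interactions.

For local couplings, the existing theory rests on monotonicity or on noise. If the players dislike crowds, then \eqref{eq:1}--\eqref{eq:4} is a degenerate elliptic problem in space-time. It has weak solutions \cite{CG,GU}, and classical ones under a coercivity condition \cite{Mu}. With individual noise, attraction can be allowed \cite{CT,CGh}, and the master equation is solvable for short times \cite{AM}. For attractive local couplings without noise, stationary solutions in dimension one were studied in \cite{GNP}. We know of no published construction of classical solutions to \eqref{eq:1}--\eqref{eq:4} with general data for such couplings, or for attractive couplings more singular than the Coulomb one, however small $s$ is.

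The reason can be seen at the uniform density. Take $H=\frac12|p|^2$, $g=0$ and $F(\cdot,\mu)=(-\Delta)^{-\beta}\mu$. Then \eqref{eq:1}--\eqref{eq:2} describe the potential flows of the Euler--Riesz system \cite{CJ}, or of a compressible ideal fluid if $\beta=0$, and the derivative of the map $\sigma_0\mapsto\sigma_s$ is the Fourier multiplier
\[
\cos\big(s|\xi|^{1-\beta}\big).
\]
For $\beta\ge1$ and small $s$ it is close to $1$. For $\beta<1$ it has a kernel for a dense set of horizons. These are the small divisors of the Dirichlet problem for the vibrating string \cite{BD,John}, and related ones occur in the search for time-periodic gas flows \cite{TY}. Moreover, the problem is quasilinear. Around a nonconstant density the coefficients vary at top order, so the formula above is no guide at the frequencies where the resonances lie.

We show that classical solvability survives for nearly all short horizons. The result covers every $\beta\in(0,1)$ in every dimension, as well as $\beta=0$ in dimension one. It allows general uniformly convex Hamiltonians, nonlinear couplings and large data, and arbitrary regularizing terms, potential or not, may be added. Section~\ref{sec:main} contains the statements. In contrast with \cite{May}, we need $H$ to be convex and $\mu$ to be smooth and positive. Purely local couplings in dimension $d\ge2$ are not covered, and we do not know whether the result holds for them.

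Let us describe the proof. We solve \eqref{eq:1}--\eqref{eq:3} forward from $\sigma_0=\nu$ (Section~\ref{sec:ivp}) and look for $\nu$ such that $\sigma_s=\mu$. In Section~\ref{sec:linear} we show that, up to elliptic factors, the derivative of $\nu\mapsto\sigma_s$ is $1+\cW$, where the unitary operator $\cW$ sends a wave from $t=0$ to $t=s$ and back. Two facts are then needed. The first is that the eigenvalues of finite-dimensional truncations of $\cW$ turn monotonically with $s$, so that they are seldom close to $-1$. The second is that $\cW$ almost commutes with a frequency cutoff, so that truncating does no harm. For $\beta>0$ the cutoff comes from a pseudodifferential logarithm of $\cW$, and no multiscale analysis or information on eigenfunctions is required. For $\beta=0$ it comes from linearizing a circle diffeomorphism. Section~\ref{sec:mfg} solves the nonlinear problem, and Section~\ref{sec:me} derives the master equation.

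Several of the tools are borrowed. The nonlinear scheme is H\"ormander's form of the Nash--Moser method \cite{Ho}; see \cite{AS} for its relation to fixed point theorems. Eigenvalue variation is a standard device in Hamiltonian PDEs, as in \cite{BB}. The logarithm is Magnus' expansion \cite{Mag}, used in the spirit of the normal forms of \cite{BGMR}. The treatment of $\beta=0$ follows ideas of \cite{Mos,Laz,BBM,FGMP}.

\section{Preliminaries}\label{sec:prelim}

\begin{itemize}
\item $\T^d=\R^d/\Z^d$, frequencies are $\xi\in2\pi\Z^d$, and $D=-i\nabla$. Measures are identified with their densities. The norm of $H^k(\T^d)$ is $\|\cdot\|_k$, and $\|\cdot\|$ is the operator norm on $L^2$. We put
\[
\cO_k(A)=\{\nu\in C^\infty(\T^d)\mid \nu\ge1/A,\ \|\nu\|_k\le A\}.
\]
\item $\Pi_0$ is the Fourier projection on $|\xi|\le1$, and $\Pi_j$, $j\ge1$, is the one on $2^{j-1}<|\xi|\le2^j$. We put $|h|_k=\sup_j2^{jk}\|\Pi_jh\|_0$.
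\item $\OPS^m$ is the class of pseudodifferential operators with symbols in $S^m_{1,0}$. We use the standard calculus \cite{Tay}: products, adjoints, the gain of one order in commutators, Sobolev bounds, parametrices, G\aa rding's inequality and invariance under diffeomorphisms. Each of these estimates involves finitely many seminorms.
\item For an operator $\cT$ we write $\bar\cT\psi=\overline{\cT\bar\psi}$. We call $\cT$ \emph{real} if $\bar\cT=\cT$, and \emph{symmetric} if $\bar\cT^*=\cT$.
\item If $\Gamma(\theta)$ is a bounded, piecewise continuous family of self-adjoint operators in $\OPS^m$, $m\le1$, its \emph{flow} is the solution operator of $\partial_\theta\psi=i\Gamma\psi$. The flow is unitary on $L^2$ and bounded on every $H^k$, $k\in\R$.
\item The letter $J$ denotes an exponent that can be made as large as desired by carrying out finitely many more steps of a construction. It may change from line to line. We write $\cT\equiv\cT'$ if $\cT-\cT'$ is bounded from $H^{-J}$ to $H^J$. The inverse of an elliptic operator always means a parametrix in this sense.
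\item Given a large frequency $N$, $Q_\lambda$ is the Fourier projection on $N/\lambda\le|\xi|\le\lambda N$. We write $\cT\approx\cT'$ if $\|\cT-\cT'\|\le CN^{-J}$, and similarly for functions. By interpolation, an error of this kind that is bounded by a fixed power of $N$ in a higher Sobolev norm is also $O(N^{-J})$ in the intermediate norms.
\item We say that $\cT$ \emph{preserves frequencies} if for every $\lambda$ there is $\lambda'$ such that $Q_{\lambda'}\cT Q_\lambda\approx\cT Q_\lambda$, and the same holds for $\cT^*$. Pseudodifferential operators and compositions with diffeomorphisms have this property, by nonstationary phase.
\end{itemize}

The next three lemmas are variants of known facts. They are proved in the Appendix, and their constants are uniform over bounded families.

\begin{lemma}\label{lem:magnus}
Let $\Gamma(\theta)$, $0\le\theta\le3$, be as above, of order $m<1$.
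\begin{enumerate}[(i)]
\item The flow of $\Gamma$ preserves frequencies.
\item The flow at $\theta=3$ is $\equiv e^{iB}$, where $B$ is self-adjoint and $B-\int_0^3\Gamma\,d\theta$ is a finite linear combination of integrals of iterated commutators of two or more operators $\Gamma(\theta_i)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:sep}
Let $B\in\OPS^a$, $a>0$, be elliptic and self-adjoint. Let $I\subset I'$ be intervals of $[0,\infty)$, with $I$ at positive distance from $[0,\infty)\setminus I'$, and let $Q=1_{I'}(|D|/N)$. If $E$ is the spectral projection of $B$ for a set at distance at least $cN^a$ from the spectrum of $QBQ$ on the range of $Q$, then $E\,1_I(|D|/N)\approx0$.
\end{lemma}

For a fixed integer $n\ge2$ let
\[
\cD=\{\alpha\in(0,\tfrac12]\mid \operatorname{dist}(l\alpha,\Z)\ge\alpha l^{-n}\text{ for all integers }l\ge1\}.
\]
If $\alpha\le\alpha_0\le\frac12$ and $\alpha\notin\cD$, then $|\alpha-p/l|<\alpha_0l^{-n-1}$ for some $1\le p\le2l\alpha_0$. Summing over $p$ and over $l\ge1/(2\alpha_0)$ gives
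\begin{equation}\label{eq:dioph}
|(0,\alpha_0]\setminus\cD|\le C\alpha_0^{n+1}.
\end{equation}

\begin{lemma}\label{lem:circle}
For every $k$ there is $k'$ with the following property. Let $\Phi=\id+s\varphi$ be a smooth circle diffeomorphism, with $\varphi\ge c>0$ bounded in $C^{k'}$. If $s>0$ is small and the rotation number $\alpha$ of $\Phi$ lies in $\cD$, then $h^{-1}\circ\Phi\circ h=\id+\alpha$ for a smooth diffeomorphism $h$ such that $h$ and $h^{-1}$ are bounded in $C^k$ independently of $s$.
\end{lemma}

\subsection{Assumptions on the coefficients}\label{sec:assume}

\begin{enumerate}
\item $H\in C^\infty(\T^d\times\R^d)$, and $\nabla^2_{pp}H$ is positive definite everywhere.
\item One of the following holds. In both cases we put $a=1-\beta$.
\begin{enumerate}[(a)]
\item $d\ge1$, $0<\beta<1$, and $R=R(D)$ is a Fourier multiplier with an even symbol in $S^{-\beta}_{1,0}$ such that $R(\xi)\ge c\langle\xi\rangle^{-\beta}$.
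\item $d=1$, $\beta=0$, and $R$ is the identity.
\end{enumerate}
\item The coupling is
\[
F(\cdot,\mu)=R\big[f(\cdot,R\mu)\big]+F_0(\cdot,\mu),
\]
where $f=f(q,z)$ is smooth and $\partial_zf>0$. In case (b), $f$ need only be defined for $z>0$.
\item $F_0$ and $g$ are regularizing. By this we mean that, for every $k$, they are smooth maps from $L^2$ to $H^k$ that are bounded on bounded sets together with all their derivatives, and that their first derivatives are bounded from $H^{-k}$ to $H^k$, uniformly on bounded sets.
\end{enumerate}

The inequality $\partial_zf>0$ says that the players are drawn to the crowd. It is the reverse of the Lasry--Lions condition.

\emph{Examples.} 1. The Riesz coupling $F(\cdot,\mu)=V+(-\Delta)^{-\beta}\mu$, with $0<\beta<1$ and $V$ smooth.

2. In dimension one, $F(q,\mu)=V(q)+\mu(q)^\theta$ with $\theta>0$, or $F(q,\mu)=V(q)+\log\mu(q)$.

3. For $F_0$ and $g$ one may take $\int\phi(q,y_1,\dots,y_m)\,\mu(dy_1)\cdots\mu(dy_m)$ with $\phi$ smooth and not necessarily symmetric. This includes the examples of \cite{GS,May}.

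\subsection{Definitions of classical solutions}\label{sec:defs}

\paragraph{MFG system.} A \emph{classical solution} of \eqref{eq:1}--\eqref{eq:4} is a pair $U,\sigma\in C^\infty([0,s]\times\T^d)$, with $\sigma>0$, that satisfies the equations pointwise.

\paragraph{Master equation.} Let $\cG$ be a set of pairs $(s,\mu)$, with $\mu$ a smooth probability density, and fix an index $k_1$. A function $u(s,\cdot,\mu)\in C^\infty(\T^d)$ defined on $\cG$ is \emph{differentiable on $\cG$} if at each $(s,\mu)\in\cG$ there are $\partial_su\in C(\T^d)$ and a bounded linear map $D_\mu u:H^{k_1}\to C(\T^d)$ such that, for all $(s',\mu')\in\cG$,
\begin{equation}\label{eq:taylor}
\big\|u(s',\cdot,\mu')-u(s,\cdot,\mu)-(s'-s)\partial_su-D_\mu u[\mu'-\mu]\big\|_{L^\infty}\le C\big(|s'-s|+\|\mu'-\mu\|_{k_1}\big)^2 .
\end{equation}
For each $q$, the functional $w\mapsto D_\mu u[w](q)$ is a distribution, and $\nabla_\mu u(s,q,\mu)$ denotes its gradient. The integral in \eqref{eq:ME} therefore means $D_\mu u[-\dv(\mu\nabla_pH(\cdot,\nabla_qu))](q)$. We call $u$ a \emph{classical solution of \eqref{eq:ME} on $\cG$} if it is differentiable on $\cG$ and \eqref{eq:ME} holds for all $(s,\mu)\in\cG$ and all $q$. On any finite-dimensional affine family of densities, \eqref{eq:taylor} determines the derivatives along the family at each Lebesgue density point of $\cG$, hence almost everywhere on $\cG$.

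\section{Main statements}\label{sec:main}

Let the coefficients be as in Section~\ref{sec:assume}, and let $n\ge2$. There are integers $k_0<k_1$ for which the first two statements hold for every $A>1$, with
\[
\cO=\cO_{k_0}(2A),\qquad \cP=\Big\{\mu\in\cO_{k_1}(A)\ \Big|\ \int\mu=1\Big\}.
\]
The set $\cP$ carries the topology of $H^{k_1}$.

\begin{stm}
(Theorem~\ref{thm:mfg}) There are $T,C>0$ and a closed set $\cG\subset[0,T]\times\cP$, containing $\{0\}\times\cP$, such that
\begin{equation}\label{eq:measure}
\big|\{s\in[0,s_0]\mid(s,\mu)\notin\cG\}\big|\le Cs_0^n\qquad\text{for all }\mu\in\cP,\ s_0\le T,
\end{equation}
and for each $(s,\mu)\in\cG$ the system \eqref{eq:1}--\eqref{eq:4} has exactly one classical solution with $\sigma_0\in\cO$.
\end{stm}

Every smooth positive probability density belongs to $\cP$ for some $A$. For any such density, the horizons in $[0,s_0]$ that admit no classical solution thus form a set of outer measure $O(s_0^n)$ for every $n$.

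\begin{stm}
(Theorem~\ref{thm:me}) With $U$ the solution above, $u(s,q,\mu)=U(s,q)$ is a classical solution of the master equation on $\cG$.
\end{stm}

\begin{stm}
(Theorem~\ref{thm:no}) Let $d=1$, $H=\frac12p^2$, $F(q,\mu)=\frac12\mu(q)^2$ and $g=0$. For every $T>0$ there are densities $\mu$, arbitrarily close to $1$ in $C^\infty$, for which \eqref{eq:1}--\eqref{eq:4} has no classical solution when $s$ lies in a certain open subinterval of $(0,T)$. In particular, the right-hand side of \eqref{eq:measure} cannot in general be replaced by zero.
\end{stm}

\section{The initial value problem}\label{sec:ivp}

Here we replace \eqref{eq:4} by $\sigma_0=\nu$. Along a solution, put
\[
v=\nabla_pH(q,\nabla U),\qquad \mathfrak a=\sigma\nabla^2_{pp}H(q,\nabla U),\qquad b=\partial_zf(q,R\sigma).
\]
The linearized system, with sources $e_1,e_2$, is
\begin{equation}\label{eq:lin}
\left\{\begin{aligned}
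\partial_t\phi+v\cdot\nabla\phi+RbR\rho+DF_0(\sigma)[\rho]&=e_1,\\
\partial_t\rho+\dv(\rho v)+\dv(\mathfrak a\nabla\phi)&=e_2 .
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{lem:ivp}
There is an integer $r=r(d)$, and for each $A$ there is $T_0>0$, such that for $\nu\in\cO_r(2A)$ the problem \eqref{eq:1}--\eqref{eq:3}, $\sigma_0=\nu$, has a unique smooth solution $(U_t[\nu],\sigma_t[\nu])$ on $[0,T_0]$. It satisfies $\sigma\ge1/(4A)$ and depends smoothly on $\nu$. For $i,k\ge0$ and $l=0,1,2$, with $k'=k+2i+r$,
\begin{equation}\label{eq:tame}
\big\|\partial_t^iD_\nu^l(U_t,\sigma_t)[w_1,\dots,w_l]\big\|_k\le C\Big((1+\|\nu\|_{k'})\prod_{p}\|w_p\|_r+\sum_p\|w_p\|_{k'}\prod_{p'\ne p}\|w_{p'}\|_r\Big).
\end{equation}
For every $k\in\R$, the solution operator of \eqref{eq:lin}, with or without the term $DF_0$, is bounded on $H^{k+1}\times H^{k-\beta}$ in terms of finitely many derivatives of $\nu$.
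\end{lemma}

\begin{proof}
This is the usual energy method; compare \cite{CJ}. The quantity
\[
E(\phi,\rho)=\int\mathfrak a\nabla\phi\cdot\nabla\phi+\phi^2+b\,(R\rho)^2
\]
is equivalent to $\|\phi\|_1^2+\|\rho\|_{-\beta}^2$. In its derivative along \eqref{eq:lin}, the two terms $\pm2\langle\dv(\mathfrak a\nabla\phi),RbR\rho\rangle$ cancel. The operator $R\dv(vR^{-1}\cdot)-v\cdot\nabla$ has order zero, so each transport term is at most $CE$ after an integration by parts. Thus
\begin{equation}\label{eq:energy}
\frac{d}{dt}E\le C\big(E+\|e_1\|_1^2+\|e_2\|_{-\beta}^2\big),
\end{equation}
where $C$ depends on a lower bound for $\sigma$ and on $\|U\|_{k_*+1}+\|\sigma\|_{k_*-\beta}$, with $k_*=d+5$.

Let $k\ge k_*$ be an integer. For $|\gamma|\le k$, the pair $\partial^\gamma(U,\sigma)$ solves \eqref{eq:lin} with sources from which the top order derivatives are absent. The tame product and composition inequalities give
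\[
\|e_1\|_1+\|e_2\|_{-\beta}\le C_k(1+\|U\|_{k+1}+\|\sigma\|_{k-\beta}),
\]
where $C_k$ depends on the same low norms. With $k=k_*$, this and \eqref{eq:2} control the low norms and the lower bound of $\sigma$ on an interval $[0,T_0]$. For larger $k$ the inequality is linear, and it gives \eqref{eq:tame} for $i=l=0$.

These estimates are unchanged if $\delta\Delta U$ and $\delta\Delta\sigma$, $0<\delta<1$, are added to the right-hand sides of \eqref{eq:1} and \eqref{eq:2}. The resulting parabolic system is locally solvable by Duhamel's formula, because its nonlinearity loses only one derivative in $H^{k+1}\times H^{k-\beta}$. Letting $\delta\to0$ gives existence. The difference of two solutions solves a homogeneous system of the form \eqref{eq:lin} with averaged coefficients. The two transport fields then differ, which does not affect \eqref{eq:energy}. This gives uniqueness and the convergence of difference quotients in $\nu$.

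The first derivative in $\nu$ solves \eqref{eq:lin} without sources, and the second solves it with sources bilinear in the first. Differentiating in $q$ and using \eqref{eq:energy} and the product inequalities again, we get \eqref{eq:tame} for $l=1,2$. Time derivatives are read off the equations. For the last assertion, apply \eqref{eq:energy} to $\langle D\rangle^k(\phi,\rho)$. The commutators of $\langle D\rangle^k$ with $v\cdot\nabla$, $RbR$ and $\dv\mathfrak a\nabla$ have orders $k$, $k-1-2\beta$ and $k+1$, so they are admissible sources.
\end{proof}

It remains to solve $\sigma_s[\nu]=\mu$. We write
\[
M=M(s,\nu)=D_\nu\sigma_s[\nu].
\]
Thus $Mw=\rho(s)$, where $(\phi,\rho)$ solves \eqref{eq:lin} without sources, $\rho(0)=w$ and $\phi(0)=Dg(\nu)[w]$. By the lemma and duality, $M$ and $M^*$ are bounded on every $H^k$, and
\begin{equation}\label{eq:near}
\|(M-1)w\|_0+\|(M^*-1)w\|_0\le Cs\|w\|_2 .
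\end{equation}

\section{The linearized problem}\label{sec:linear}

Unless stated otherwise, constants in this section are uniform for $s\le T_0$ and $\nu\in\cO$. The exponent $J$ is eventually fixed in terms of $n,d,\beta$, so only finitely many estimates are used. Each involves a finite number of derivatives of $\nu$, and this number does not depend on $A$. We take $k_0$ larger than all of these numbers.

Put $\kappa=a/2$ and $\tau=d+2n+1$. Given $L\ge1$, let $P_j$ be the Fourier projection on $|\xi|\le L2^j$.

\begin{defn}\label{def:nr}
Given $L$ and $\eps\in(0,1)$, the pair $(s,\nu)$ is \emph{nonresonant} if for every $j\ge0$ and $y=\Pi_jy$ there is $w=P_jw$ with
\begin{equation}\label{eq:nr}
\|w\|_0\le2^{j\tau}\|y\|_0,\qquad\|Mw-y\|_0\le\eps2^{-j\kappa}\|y\|_0,
\end{equation}
and the same is true with $M^*$ in place of $M$.
\end{defn}

This is a closed condition, since $w$ ranges over a finite-dimensional ball. The section is devoted to the following result.

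\begin{prop}\label{prop:nr}
There is $k_0$, and for each $A$ there is $L$, with the following property. For all $\eps\in(0,1)$ and $\Lambda>0$ there are $T,C>0$ such that, if $s\mapsto\nu^s\in\cO$ is $\Lambda$-Lipschitz from $[0,T]$ to $H^{k_0}$, then
\[
\big|\{s\le s_0\mid(s,\nu^s)\text{ is resonant}\}\big|\le Cs_0^n\qquad\text{for all }s_0\le T.
\]
\end{prop}

\subsection{The return operator}

Let $X_t$ be the flow of the field $v$, with $X_0=\id$, and let $C_t\phi=\phi\circ X_t$. Then $C_t^*$ is the pushforward of densities. By Duhamel's formula, the terms $DF_0$ and $Dg$ change $M$ by an operator $\equiv0$. Without them, the functions $\tilde\phi=C_t\phi$ and $\tilde\rho=(C_t^*)^{-1}\rho$ satisfy
\begin{equation}\label{eq:lagr}
\partial_t\tilde\phi=-\cK\tilde\rho,\qquad\partial_t\tilde\rho=\cA\tilde\phi,\qquad\tilde\phi(0)=0,
\end{equation}
where
\[
\cK=C_tRbRC_t^*\in\OPS^{-2\beta},\qquad \cA=-(C_t^*)^{-1}\dv\mathfrak a\nabla C_t^{-1}\in\OPS^2 .
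\]
Both operators are real, symmetric and elliptic, with positive even principal symbols $p_\cK$ and $p_\cA$. Their derivatives in $t$ and $\nu$ are bounded in the same classes, because differentiating a conjugation by $C_t$ produces a commutator with a vector field. Let $\omega=(p_\cK p_\cA)^{1/2}$, which is elliptic of order $a$. If $\tilde M$ is the map $\tilde\rho(0)\mapsto\tilde\rho(s)$, then
\begin{equation}\label{eq:MM}
M\equiv C_s^*\tilde M .
\end{equation}

\begin{lemma}\label{lem:ricc}
There are a real symmetric elliptic $Y(t)\in\OPS^{(1+\beta)/2}$, a real symmetric $S\in\OPS^{-a}$, and a self-adjoint $\Omega(t)\in\Op(\omega)+\OPS^0$ such that
\begin{equation}\label{eq:cos}
\tilde M\equiv\tfrac12Y(s)\big[W(1+iS)+\bar W(1-iS)\big]Y(0)^{-1},
\end{equation}
where $W$ is the flow of $\Omega$ from $0$ to $s$. The operators $Y,S,\Omega$ do not depend on $s$, and they are bounded in their classes together with their first derivatives in $t$ and $\nu$.
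\end{lemma}

\begin{proof}
\emph{Step 1.} We construct a symmetric $Z(t)\in\OPS^{-1-\beta}$ with
\begin{equation}\label{eq:ricc}
\partial_tZ+\cK+Z\cA Z\equiv0 .
\end{equation}
Start from $i$ times a real symmetric operator with principal symbol $(p_\cK/p_\cA)^{1/2}$. The left-hand side $\mathcal R$ of \eqref{eq:ricc} is then symmetric, of order $-2\beta-a$. Let $Z_*$ be symmetric with principal symbol $(2i\omega)^{-1}$. Since $Z\cA$ and $\cA Z$ have principal symbol $i\omega$, subtracting $\frac12(Z_*\mathcal R+\mathcal RZ_*)$ from $Z$ lowers the order of $\mathcal R$ by $a$. Finitely many such steps give \eqref{eq:ricc}.

Write $Z=Z_1+iZ_2$ with $Z_1,Z_2$ real and symmetric. All the corrections have order at most $-2\beta-2a=-2$. Hence $Z_1\in\OPS^{-2}$, and $Z_2$ is elliptic with a positive principal symbol. In the same way we find $Y$ with $YZ_2Y\equiv1$: start from the symbol $(p_\cA/p_\cK)^{1/4}$, and repeatedly subtract $\frac14(Y\mathcal R+\mathcal RY)$, where now $\mathcal R=YZ_2Y-1$. Put $S=(YZ_1Y)(0)$. The bounds on derivatives in $t$ and $\nu$ are preserved by all these operations.

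\emph{Step 2.} For a real solution of \eqref{eq:lagr}, let $\psi=Y(\tilde\phi-\bar Z\tilde\rho)$. The conjugate of \eqref{eq:ricc} gives
\[
\partial_t\psi\equiv\mathcal L\psi,\qquad\mathcal L=(\partial_tY)Y^{-1}-Y\bar Z\cA Y^{-1}\in i\Op(\omega)+\OPS^0 .
\]
Since $\bar Z^*=Z$ and $Y^{-2}\equiv Z_2$,
\[
Y^{-1}(\mathcal L+\mathcal L^*)Y^{-1}\equiv-\partial_tZ_2-\bar Z\cA Z_2-Z_2\cA Z=-(\partial_tZ_2+Z_1\cA Z_2+Z_2\cA Z_1).
\]
This is $\equiv0$, by the imaginary part of \eqref{eq:ricc}. So $\mathcal L\equiv i\Omega$, where $\Omega$ is the self-adjoint part of $-i\mathcal L$. Finally, $\operatorname{Im}\psi\equiv Y^{-1}\tilde\rho$, and $\tilde\phi(0)=0$ gives $\psi(0)\equiv i(1+iS)Y(0)^{-1}\tilde\rho(0)$. Taking the imaginary part of $\psi(s)\equiv W\psi(0)$ yields \eqref{eq:cos}.
\end{proof}

Let $S_1\in\OPS^{-a}$ be a Taylor polynomial of high degree of $2\arctan S$, so that $e^{iS_1}(1-iS)\equiv1+iS$. The \emph{return operator} is the unitary operator $\cW=\bar W^{-1}We^{iS_1}$. By \eqref{eq:MM} and \eqref{eq:cos},
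\begin{equation}\label{eq:factor}
M\equiv\cE_1(1+\cW)\cE_0,\qquad\cE_1=\tfrac12C_s^*Y(s)\bar W,\qquad\cE_0=(1-iS)Y(0)^{-1}.
\end{equation}
Moreover, $\cW$ is the flow at $\theta=3$ of the self-adjoint family
\begin{equation}\label{eq:Gamma}
\Gamma(\theta)=\begin{cases}S_1,&0\le\theta<1,\\ s\,\Omega(s(\theta-1)),&1\le\theta<2,\\ s\,\bar\Omega(s(3-\theta)),&2\le\theta\le3.\end{cases}
\end{equation}
Since $\omega$ is real and even in $\xi$, it is also the principal symbol of $\bar\Omega$. If $\beta>0$, all these flows preserve frequencies, by Lemma~\ref{lem:magnus}.

Suppose now that $\beta=0$ and $d=1$. Then $\omega=c(t,y)|\xi|$ with $c>0$, and $\Gamma$ differs by an operator of order zero from
\[
\Gamma_0=\tfrac s2\big(\gamma|D|+|D|\gamma\big),
\]
where $\gamma(\theta,y)$ equals $0$, $c(s(\theta-1),y)$ and $c(s(3-\theta),y)$ on the three intervals. Let $V_\theta$ be the flow of $\Gamma_0$. The projections $\Pi_\pm$ on positive and negative frequencies commute with multiplications modulo smoothing operators. Hence
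\begin{equation}\label{eq:V}
V_\theta\equiv V_\theta^+\Pi_++V_\theta^-\Pi_-,
\end{equation}
where $V_\theta^\pm$ is the unitary change of variables that solves $\partial_\theta\psi=\pm\frac s2(\gamma\partial_y+\partial_y\gamma)\psi$. So $V_\theta$ preserves frequencies, and conjugation by $V_\theta$ preserves $\OPS^m$. The flow of $\Gamma$ is $V_\theta$ times the flow of $V_\theta^{-1}(\Gamma-\Gamma_0)V_\theta$, so it preserves frequencies as well.

Let $\Phi$ be the map at $\theta=3$ of the equation $\dot y=s\gamma(\theta,y)$, and let $\alpha=\alpha(s,\nu)$ be its rotation number. Since $\gamma(\theta)=\gamma(4-\theta)$ on $[1,3]$,
\begin{equation}\label{eq:Vpm}
V_3^\pm\psi=\big((\Phi^{\pm1})'\big)^{1/2}\,\psi\circ\Phi^{\pm1}.
\end{equation}

\subsection{Small divisors}

In this subsection $\nu=\nu^s$ is a path as in Proposition~\ref{prop:nr}, and constants may depend on $\Lambda$.

\begin{lemma}\label{lem:turn}
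Fix $\lambda$, put $Q=Q_\lambda$, and let $\cW_N(s)$ be the flow of $Q\Gamma Q$ at $\theta=3$, acting on the range of $Q$. If $T$ is small and $N$ is large, then for $0<\eta<1$,
\[
\big|\{s\le T\mid\operatorname{dist}(-1,\operatorname{spec}\cW_N(s))<\eta\}\big|\le C\eta N^d .
\]
\end{lemma}

\begin{proof}
The unitary matrix $\cW_N$ is Lipschitz in $s$. If $\cW_N^\theta$ denotes the flow up to $\theta$, then for almost every $s$,
\[
\Theta:=-i\cW_N^{-1}\frac{d\cW_N}{ds}=\int_0^3(\cW_N^\theta)^{*}\,Q\frac{d\Gamma}{ds}Q\,\cW_N^\theta\,d\theta .
\]
On $[0,1)$ the integrand has norm at most $C\Lambda N^{-a}$. On $[1,3]$, the operator $d\Gamma/ds$ is $\Omega$ or $\bar\Omega$ plus a term of size $Cs(1+\Lambda)$ in $\OPS^a$. G\aa rding's inequality now gives $cN^a\le\Theta\le CN^a$.

Let $\zeta\ge0$ be a smooth function on the unit circle that equals $1$ where $|1+z|\le\eta$ and has mean $\bar\zeta\le C\eta$. Let $\zeta_1$ be a primitive of $\zeta-\bar\zeta$ with respect to the angle, with $|\zeta_1|\le C\eta$. Then
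\[
\frac{d}{ds}\tr\zeta_1(\cW_N)=\tr\big(\zeta(\cW_N)\Theta\big)-\bar\zeta\tr\Theta,
\]
as one checks on the monomials $z^l$. The dimension is at most $CN^d$, so integration yields
\[
cN^a\int_0^T\tr\zeta(\cW_N)\,ds\le C\eta N^d(1+N^a).
\]
On the set in the statement, $\tr\zeta(\cW_N)\ge1$.
\end{proof}

\begin{lemma}\label{lem:rot}
Let $\beta=0$. If $T$ is small, then $|\{s\le s_0\mid\alpha(s,\nu^s)\notin\cD\}|\le Cs_0^{n+1}$ for $s_0\le T$.
\end{lemma}

\begin{proof}
Write $\Phi_s$ and $\alpha(s)$. For $\theta\in[1,3]$ we have $\frac{d}{ds}(s\gamma)=\gamma+O(s)\ge c$, so $\Phi_s\ge\Phi_{s_1}+c(s-s_1)$ for $s\ge s_1$. Thus $\alpha(s)$ is continuous, nondecreasing and comparable to $s$. Call $s$ good if $\alpha(s)\in\cD$. The good horizons form a closed subset of $(0,T]$, which accumulates at $0$ by \eqref{eq:dioph}.

If $s_1$ is good, we conjugate the last inequality by the diffeomorphism of Lemma~\ref{lem:circle} and obtain $\alpha(s)\ge\alpha(s_1)+c'(s-s_1)$ for $s\ge s_1$. Each component $(s_1,s_2)$ of the set of bad horizons in $(0,s_0)$ has a good left endpoint. Its length is therefore at most $C(\alpha(s_2)-\alpha(s_1))$. The intervals $(\alpha(s_1),\alpha(s_2))$ are disjoint subsets of $(0,Cs_0]\setminus\cD$, and \eqref{eq:dioph} applies.
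\end{proof}

\subsection{An almost invariant frequency cutoff}

\begin{lemma}\label{lem:cut}
Let $N$ be large and $s>N^{-3a/2}$. If $\beta=0$, assume also that $s$ is small and $\alpha(s,\nu)\in\cD$. For every $\lambda$ there are a number $\lambda'$, independent of $s,\nu,N$, and an orthogonal projection $\chi$ such that
\begin{equation}\label{eq:chi}
\chi\cW\approx\cW\chi,\qquad\chi Q_\lambda\approx Q_\lambda,\qquad Q_{\lambda'}\chi\approx\chi .
\end{equation}
\end{lemma}

\begin{proof}
We write $\cT\in s\OPS^m$ if $\cT/s$ is uniformly bounded in $\OPS^m$.

\emph{Step 1.} Let $\zeta$ be a smooth function of $|D|/N^{9/10}$ that vanishes for $|\xi|\le N^{9/10}$ and equals $1$ for $|\xi|\ge2N^{9/10}$. On its support, $|\xi|^{-5a/3}\le N^{-3a/2}<s$. Hence $\zeta S_1\zeta\in s\OPS^{2a/3}$. Let $\Gamma'$ and $\cW'$ be obtained by substituting $\zeta S_1\zeta$ for $S_1$ in \eqref{eq:Gamma}. The operator $S_1-\zeta S_1\zeta$ has norm $O(N^{9J/10})$ from $H^{-J}$ to $L^2$ and from $L^2$ to $H^J$. By Duhamel's formula, so does $\cW-\cW'$. Its product with any $Q_\lambda$, on either side, is thus $O(N^{-J/10})$. It is therefore enough to prove \eqref{eq:chi} for $\cW'$.

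\emph{Step 2: the case $\beta>0$.} By Lemma~\ref{lem:magnus}, $\cW'\equiv e^{isB}$, where $B$ is self-adjoint and
\[
B\in\Op\Big(2\int_0^1\omega(s\theta)\,d\theta\Big)+\OPS^{a'},\qquad a'=\max(2a/3,\,2a-1)<a .
\]
Hence $c\langle D\rangle^a-C\le B\le C\langle D\rangle^a$. Choose $\lambda_1$ so that the compression of $B$ to the range of $Q_{2\lambda}$ has its spectrum in $[2N^a/\lambda_1,\lambda_1N^a/2]$. Let $\chi$ be the spectral projection of $B$ for $[N^a/\lambda_1,\lambda_1N^a]$. Then choose $\lambda'$ so that the compressions of $B$ to $\{|\xi|\le2N/\lambda'\}$ and to $\{|\xi|\ge\lambda'N/2\}$ have no spectrum in $[N^a/(2\lambda_1),2\lambda_1N^a]$. Lemma~\ref{lem:sep}, with $E=1-\chi$ and then with $E=\chi$, gives the last two relations in \eqref{eq:chi}. The first follows from the third, because $\chi$ commutes with $e^{isB}$.

\emph{Step 3: the case $\beta=0$.} Let $h$ be given by Lemma~\ref{lem:circle}, and let $\mathcal V\psi=(h')^{1/2}\psi\circ h$. By \eqref{eq:V} and \eqref{eq:Vpm}, $\mathcal VV_3\mathcal V^{-1}\equiv e^{i\alpha|D|}$. The operator $V_3^{-1}\cW'$ is the flow of $V_\theta^{-1}(\Gamma'-\Gamma_0)V_\theta\in s\OPS^{2/3}$. Lemma~\ref{lem:magnus} then shows that the following holds with $m=2/3$ and $\ell=0$:
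\begin{equation}\label{eq:nf}
\mathcal V\cW'\mathcal V^{-1}\equiv e^{i\alpha|D|}e^{i(\ell(D)+B)},\qquad\ell(D)\in s\OPS^{2/3},\quad B\in s\OPS^m .
\end{equation}
Here $\ell(D)$ and $B$ are self-adjoint, and $\mathcal V$ is unitary and preserves frequencies. We show that $m$ can be lowered by $1/3$.

Write $B=\sum_le^{2\pi ily}b_l(D)$, and let $\Xi$ be the self-adjoint part of
\[
\sum_{l\ne0}e^{2\pi ily}\,\frac{b_l(D)}{1-e^{-2\pi il\alpha\operatorname{sgn}D}},
\]
where $\operatorname{sgn}0=1$. The denominators have modulus at least $cs|l|^{-n}$, and the symbols $b_l/s$ decay rapidly in $l$. So $\Xi$ is uniformly bounded in $\OPS^m$.

Let $\Xi_\alpha=e^{-i\alpha|D|}\Xi e^{i\alpha|D|}$. This conjugation multiplies the $l$-th coefficient by $e^{-i\alpha(|\xi+2\pi l|-|\xi|)}$. The factor equals $e^{-2\pi il\alpha\operatorname{sgn}\xi}$ if $|\xi|>2\pi|l|$, and differs from it by $O(s|l|)$ otherwise. Therefore
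\[
\Xi_\alpha-\Xi+B-b_0(D)\in s\OPS^{-J}.
\]
Replacing $\mathcal V$ by $e^{i\Xi}\mathcal V$ turns the right-hand side of \eqref{eq:nf} into $e^{i\alpha|D|}e^{i\Xi_\alpha}e^{i(\ell(D)+B)}e^{-i\Xi}$. By Lemma~\ref{lem:magnus}, the product of the last three factors is $\equiv e^{iB_+}$, where $B_+$ is $\Xi_\alpha+\ell(D)+B-\Xi$ plus iterated commutators of the three operators $\Xi$, $\Xi_\alpha-\Xi$ and $\ell(D)+B$. A nonzero commutator involves at least two of the three. It thus contains a factor of size $s$ and a factor of order $m$, and it lies in $s\OPS^{m-1/3}$. This is \eqref{eq:nf} with $\ell+b_0$ and $m-1/3$.

After finitely many steps, $\mathcal V\cW'\mathcal V^{-1}$ is $\equiv$ a Fourier multiplier. We take $\chi=\mathcal V^{-1}Q_{\lambda_1}\mathcal V$ with $\lambda_1$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nr}}

Let $N=2^j$, $y=\Pi_jy$ and $\|y\|_0=1$. Since $M$ is real, it suffices to find a complex $w$. The number $N_0$ below is chosen large in terms of $A,\eps,\Lambda$, and $T$ is chosen after it. The choice of $L$ depends on $A$, but not on $\eps$ or $\Lambda$.

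\emph{Case 1: $N<N_0$.} By \eqref{eq:near}, $w=y$ satisfies \eqref{eq:nr} for both $M$ and $M^*$ if $T$ is small.

\emph{Case 2: $N\ge N_0$ and $s\le N^{-3a/2}$.} Integrating \eqref{eq:lagr} twice shows that $\tilde M-1$ has norm $O(s^2)$ from $H^{k+2a}$ to $H^k$. Take $w=P_j(C_s^*)^{-1}y$, with $L$ so large that $w\approx(C_s^*)^{-1}y$. By \eqref{eq:MM},
\[
\|Mw-y\|_0\le C(s^2N^{2a}+N^{-J})\le CN^{-a}\le\eps N^{-\kappa}.
\]
For $M^*$, take $w=P_jC_s^{-1}y$.

\emph{Case 3: $N\ge N_0$ and $s>N^{-3a/2}$.} If $\beta=0$, we discard the horizons of Lemma~\ref{lem:rot}, which do not depend on $N$. Choose $\lambda$ so that $y_1=Q_\lambda\cE_1^{-1}y$ satisfies $\cE_1y_1\approx y$. Let $\chi$ and $\lambda'\ge\lambda$ be as in Lemma~\ref{lem:cut}. Choose $Q=Q_{\lambda''}$, $\lambda''\ge\lambda'$, so that the flow of $\Gamma$ between any two times maps the range of $Q_{\lambda'}$ into the range of $Q$, up to $O(N^{-J})$. A solution that starts in the range of $Q_{\lambda'}$ then solves the truncated equation up to $O(N^{-J})$, in either direction of time. With $\cW_N$ as in Lemma~\ref{lem:turn}, we take adjoints and obtain
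\begin{equation}\label{eq:trunc}
\chi\cW Q\approx\chi\cW_NQ,\qquad\chi\cW^*Q\approx\chi\cW_N^*Q .
\end{equation}

We discard the horizons for which $\operatorname{dist}(-1,\operatorname{spec}\cW_N)<N^{1-\tau}$. If $s\le s_0$, the present case occurs only for $N>s_0^{-2/3}$. By Lemma~\ref{lem:turn}, the total measure discarded from $[0,s_0]$ is at most
\[
C\sum_{N=2^j>s_0^{-2/3}}N^{-2n}\le Cs_0^n .
\]
For the remaining horizons put
\[
z=(1+\cW_N)^{-1}y_1,\qquad x=Q_{\lambda'}\chi z,\qquad w=P_j\cE_0^{-1}x,
\]
with $L$ so large that $\cE_0w\approx x$. We have $\|z\|_0\le N^{\tau-1}\|y_1\|_0$, and this fixed power of $N$ is absorbed by taking $J$ large. By \eqref{eq:chi} and \eqref{eq:trunc},
\[
(1+\cW)x\approx\chi(1+\cW)z\approx\chi(1+\cW_N)z=\chi y_1\approx y_1 .
\]
Now \eqref{eq:factor} gives $Mw\approx y$. The orders of $\cE_0$ and $\cE_1$ are opposite, so $\|w\|_0\le CN^{\tau-1}\le N^\tau$. This proves \eqref{eq:nr}. The same argument applies to $M^*\equiv\cE_0^*(1+\cW^*)\cE_1^*$. \qed

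\section{Solving the MFG system}\label{sec:mfg}

\subsection{Regularized inverses}

We first define approximate inverses of $M$ that make sense at resonant horizons too. Put $\eps_j=\eps2^{-j\kappa}$ and $\eta_j=\eps_j2^{-j\tau}$. For $s\le T_0$ and $\nu\in\cO$, let
\[
G_j(s,\nu)=(P_jM^*MP_j+\eta_j^2)^{-1}P_jM^*\Pi_j,\qquad E_j(s,\nu)=MG_j-\Pi_j .
\]
Thus $G_jh$ is the minimizer of
\begin{equation}\label{eq:tik}
\|Mw-\Pi_jh\|_0^2+\eta_j^2\|w\|_0^2
\end{equation}
over the range of $P_j$. Comparing with $w=0$ gives $\|G_j\|\le\eta_j^{-1}\le\eps^{-1}2^{j(\tau+1)}$.

\begin{lemma}\label{lem:sum}
Let $k,p,c>0$.
\begin{enumerate}[(i)]
\item If $\|e_j\|_l\le c\,2^{j(l-k)}$ for $l=0$ and $l=k+1$, then $|\sum_je_j|_k\le Cc$.
\item There is $l=l(k,p)$ such that, if $\|e_j\|_0\le3c\,\eps_j2^{-jk}$ and $\|e_j\|_l\le C'c\,\eps^{-1}2^{j(l+p-k)}$, then $|\sum_je_j|_{k+\kappa/2}\le C\eps^{1/2}c$, with $C$ independent of $\eps$ and $c$.
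\end{enumerate}
\end{lemma}

\begin{proof}
For (i), estimate $\Pi_ie_j$ using $l=0$ if $j\ge i$, and $l=k+1$ if $j<i$. For (ii), put $l_1=k+\kappa/2+1$ and $\theta=l_1/l$. Interpolation gives
\[
\|e_j\|_{l_1}\le Cc\,\eps^{1-2\theta}2^{j(l_1-k-\kappa+\theta(\kappa+p))}.
\]
Take $l$ so large that $\theta\le1/4$ and $\theta(\kappa+p)\le\kappa/2$, and apply (i).
\end{proof}

Put $m_0=\tau+r+d+2$. We increase $k_0$, for the last time, so that $k_0>m_0+2r+4$ and so that $M$ and $M^*$ are uniformly bounded on $H^l$ for $l=l(m_0,\tau+1)$.

\begin{lemma}\label{lem:inv}
If $\eps$ is small and $(s,\nu)$ is nonresonant, then $M$ has a right inverse $M^{-1}:H^{m_0}\to H^{r+d}$ of norm at most $C_\eps$, and
\begin{equation}\label{eq:inj}
\|w\|_{-m_0}\le C_\eps\|Mw\|_0\qquad\text{for all }w\in L^2 .
\end{equation}
\end{lemma}

\begin{proof}
Inserting \eqref{eq:nr} in \eqref{eq:tik} gives $\|E_j\|\le\sqrt2\,\eps_j$. The operator $G=\sum_jG_j$ satisfies $\|Gh\|_{r+d}\le C_\eps|h|_{m_0}$ and $MG=1+\sum_jE_j$. By Lemma~\ref{lem:sum}(ii), $\sum_jE_j$ has norm at most $C\eps^{1/2}\le1/2$ for $|\cdot|_{m_0}$. A Neumann series gives the right inverse. The same argument applies to $M^*$. Hence every $z\in H^{m_0}$ equals $M^*y$ with $\|y\|_0\le C_\eps\|z\|_{m_0}$, and $\langle w,z\rangle=\langle Mw,y\rangle$ gives \eqref{eq:inj}.
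\end{proof}

\subsection{Existence and uniqueness}

\begin{thm}\label{thm:mfg}
There is $k_1$ such that for every $A$ there are $T,C>0$, a Lipschitz map $\nu:[0,T]\times\cP\to H^{k_0}$ with values in $\cO$, and a closed set $\cG\subset[0,T]\times\cP$ with the following properties.
\begin{enumerate}[(i)]
\item $\cG$ contains $\{0\}\times\cP$ and satisfies \eqref{eq:measure}.
\item If $(s,\mu)\in\cG$ and $\nu=\nu(s,\mu)$, then $(s,\nu)$ is nonresonant, $\|\nu-\mu\|_{k_0}\le Cs$, and $(U[\nu],\sigma[\nu])$ is the only classical solution of \eqref{eq:1}--\eqref{eq:4} with $\sigma_0\in\cO$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $m=k_0+\tau+2$. We choose an index $k\ge m$ and then $k_1$, both large and independent of $A$. Given $A$, we choose $\eps$, a radius $\varrho$ and $T$ small, in this order. Constants that depend on $\eps$ are written $C_\eps$.

\emph{Step 1: the scheme.} Fix $s\le T$ and $\mu\in\cP$. For $h$ in the ball $\mathcal B=\{|h|_k\le\varrho\}$, define
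\[
\nu_0=\mu,\qquad w_j=G_j(s,\nu_j)h,\qquad\nu_{j+1}=\nu_j+w_j .
\]
Since $w_j=P_jw_j$,
\begin{equation}\label{eq:wj}
\|w_j\|_l\le C_l\,\eps^{-1}2^{j(l+\tau+1-k)}|h|_k .
\end{equation}
Thus $\sum_j\|w_j\|_{k_0}\le C_\eps|h|_k$. For small $\varrho$, all the $\nu_j$ lie in the convex set $\cO$, and they converge in $H^{k_0}$ to a limit $\nu$. Since $\nu_j-\mu$ is bounded in $L^2$ and has frequencies at most $L2^j$, we also have $\|\nu_j\|_l\le\|\mu\|_l+C_l2^{jl}$.

Write $E_j=E_j(s,\nu_j)$ and
\[
e_j=\sigma_s[\nu_{j+1}]-\sigma_s[\nu_j]-M(s,\nu_j)w_j=\int_0^1\big(M(s,\nu_j+\theta w_j)-M(s,\nu_j)\big)w_j\,d\theta .
\]
Telescoping gives
\begin{equation}\label{eq:tele}
\lim_j\sigma_s[\nu_j]=\sigma_s[\mu]+h+\sum_j(E_jh+e_j).
\end{equation}
At a resonant horizon $E_j$ need not be small, so we damp it by the factor $\vartheta_j=\min(1,3\eps_j/\|E_j\|)$. We look for a fixed point of
\[
\mathfrak m(h)=\mu-\sigma_s[\mu]-\sum_j(\vartheta_jE_jh+e_j).
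\]

\emph{Step 2: $\mathfrak m$ maps $\mathcal B$ into itself.} By the definition of $\vartheta_j$, by \eqref{eq:tame} and by \eqref{eq:wj},
\begin{align*}
\|\vartheta_jE_jh\|_0&\le3\eps_j2^{-jk}|h|_k,\\
\|E_jh\|_l&\le C_l\,\eps^{-1}2^{j(l+2r+\tau+1-k)}|h|_k,\\
\|e_j\|_l&\le C_l\,\eps^{-2}2^{j(l+3r+2\tau+2-2k)}|h|_k^2,
\end{align*}
where $C_l$ depends on $\|\mu\|_{l+r}$. If $k\ge3r+2\tau+3$, Lemma~\ref{lem:sum} yields
\begin{equation}\label{eq:gain}
|\mathfrak m(h)|_{k+\kappa/2}\le Cs+C\eps^{1/2}|h|_k+C_\eps|h|_k^2 .
\end{equation}
Only finitely many norms of $\mu$ enter, and $k_1$ is chosen to control them. Our choice of $\eps,\varrho,T$ then gives $\mathfrak m(\mathcal B)\subset\mathcal B$.

\emph{Step 3: contraction.} Consider two triples $(s,\mu,h)$ and $(\tilde s,\tilde\mu,\tilde h)$. Denote differences by $\delta$, and put
\[
\Delta=|\delta s|+\|\delta\mu\|_{k_1}+|\delta h|_m .
\]
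Below, $p$ is an exponent that depends only on $m,r,\tau$, and we take $k\ge p+1$. By \eqref{eq:tame} and the formula for $G_j$, the $L^2$ operators $G_j$ and $E_j$ are Lipschitz in $(s,\nu)\in\R\times H^{k_0}$, with constant $C_\eps2^{jp}$. So is $\vartheta_j$, because $|\delta\vartheta_j|\le\|\delta E_j\|/(3\eps_j)$. Therefore
\[
\|\delta w_j\|_{k_0}\le C_\eps2^{-j}|\delta h|_m+C_\eps\varrho\,2^{j(p-k)}\big(|\delta s|+\|\delta\nu_j\|_{k_0}\big).
\]
The discrete Gronwall inequality gives
\begin{equation}\label{eq:lipnu}
\sup_j\|\delta\nu_j\|_{k_0}\le C_\eps\Delta .
\end{equation}
The functions $\delta w_j$ and $\delta\nu_j-\delta\mu$ have frequencies at most $L2^j$, so their norms in $H^{m+r}$ are at most $C_\eps2^{j(m+r)}\Delta$.

Now write $\delta(\vartheta_jE_jh)=\vartheta_jE_j\delta h+\delta(\vartheta_jE_j)\tilde h$. By Lemma~\ref{lem:sum}(ii) at the index $m$,
\[
\Big|\sum_j\vartheta_jE_j\delta h\Big|_m\le C\eps^{1/2}|\delta h|_m .
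\]
Each term of $\delta(\vartheta_jE_j)\tilde h$ contains the factor $\Pi_j\tilde h$. By the integral formula for $e_j$, each term of $\delta e_j$ contains a factor $w_j$ or $\tilde w_j$. Using \eqref{eq:tame} and \eqref{eq:wj}, and increasing $p$ if needed, we bound all these terms in $H^m$ by $C_\eps\varrho\,2^{j(p-k)}\Delta$. Altogether,
\[
|\delta\mathfrak m(h)|_m\le(C\eps^{1/2}+C_\eps\varrho)|\delta h|_m+C_\eps\big(|\delta s|+\|\delta\mu\|_{k_1}\big).
\]
The ball $\mathcal B$ is complete for $|\cdot|_m$. So $\mathfrak m$ has a unique fixed point $h(s,\mu)\in\mathcal B$, which is Lipschitz in $(s,\mu)$. By \eqref{eq:lipnu}, the corresponding $\nu(s,\mu)$ is Lipschitz into $H^{k_0}$, with a constant $\Lambda$ that does not increase when $T$ is reduced. By \eqref{eq:gain}, $|h|_k\le Cs$, and so $\|\nu-\mu\|_{k_0}\le C_\eps s$.

\emph{Step 4: smoothness.} Estimate \eqref{eq:gain} holds with any $k'\ge k$ in place of $k$, with constants that depend on $k'$ and on higher norms of $\mu$. Since $h=\mathfrak m(h)$, finiteness of $|h|_{k'}$ implies finiteness of $|h|_{k'+\kappa/2}$. Hence $h$ is smooth, and so is $\nu$, by \eqref{eq:wj}. Thus $\nu(s,\mu)\in\cO$ for every $s\le T$.

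\emph{Step 5: removing the damping.} Let $\cG$ be the set of $(s,\mu)$ for which $(s,\nu(s,\mu))$ is nonresonant. It is closed, and it contains $\{0\}\times\cP$ because $M(0,\nu)=1$. After reducing $T$, Proposition~\ref{prop:nr} applied to the path $s\mapsto\nu(s,\mu)$ gives \eqref{eq:measure}.

Let $(s,\mu)\in\cG$, let $y=\Pi_jy$ with $\|y\|_0=1$, and let $w$ satisfy \eqref{eq:nr} for $M(s,\nu)$. By \eqref{eq:tame} and \eqref{eq:wj},
\[
\|(M(s,\nu_j)-M(s,\nu))w\|_0\le C\|\nu-\nu_j\|_r\|w\|_r\le C_\eps\varrho\,2^{j(2r+2\tau+1-k)}\le\eps_j
\]
for small $\varrho$. Inserting $w$ in \eqref{eq:tik} at $(s,\nu_j)$ gives $\|E_j\|\le\sqrt5\,\eps_j$. So $\vartheta_j=1$ for all $j$, and \eqref{eq:tele} together with $h=\mathfrak m(h)$ gives $\sigma_s[\nu]=\mu$. Thus $(U[\nu],\sigma[\nu])$ is a classical solution. Each $\sigma_t$ is a probability density, since \eqref{eq:2} conserves mass.

\emph{Step 6: uniqueness.} By Lemma~\ref{lem:ivp}, any other classical solution with $\sigma_0=\nu'\in\cO$ is $(U[\nu'],\sigma[\nu'])$, and $\sigma_s[\nu']=\mu$. Both $\nu$ and $\nu'$ are within $Cs$ of $\mu$ in $L^2$, and both are bounded in $H^{k_0}$. By interpolation, $\|\nu'-\nu\|_{2r+m_0}$ is small when $T$ is. Taylor's formula, \eqref{eq:inj} and interpolation give
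\[
\|\nu'-\nu\|_{-m_0}\le C_\eps\|\nu'-\nu\|_r^2\le C_\eps\|\nu'-\nu\|_{-m_0}\|\nu'-\nu\|_{2r+m_0}.
\]
Hence $\nu'=\nu$.
\end{proof}

\subsection{Horizons without a solution}

\begin{thm}\label{thm:no}
Let $d=1$, $H=\frac12p^2$, $F(q,\mu)=\frac12\mu(q)^2$ and $g=0$. Let $k\ge1$ be an integer, and let $\delta>0$ be small enough in terms of $k$. If $\mu=1+\delta\sin2\pi kq$ and $|4ks-1|\le\delta^2$, then \eqref{eq:1}--\eqref{eq:4} has no solution with $U\in C^2$ and $\sigma\in C^1$ on $[0,s]\times\T$.
\end{thm}

\begin{proof}
For such a solution, the functions $z_\pm=\partial_qU\pm\sigma$ solve $\partial_tz+z\partial_qz=0$. Their characteristic maps at time $s$ are the increasing homeomorphisms $X_\pm=\id\pm s\sigma_0$ of $\R$, and $sz_\pm(s,\cdot)=\id-X_\pm^{-1}$. Hence $2s\mu=X_-^{-1}-X_+^{-1}$. Since $X_++X_-=2\,\id$, the map $\Phi=X_+\circ X_-^{-1}$ satisfies $\Phi^{\pm1}=2X_\mp^{-1}-\id$, and so $\Phi-\Phi^{-1}=4s\mu$. In the variable $x=kq$ this reads
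\begin{equation}\label{eq:leap}
\Phi(x)-\Phi^{-1}(x)=4ks\,(1+\delta\sin2\pi x),\qquad\Phi(x+k)=\Phi(x)+k .
\end{equation}
It follows that $0<\Phi-\id<2$. The means of $\Phi-\id$ and $\Phi^{-1}-\id$ over a period are opposite, so the first equals $2ks$.

Suppose that solutions exist along a sequence $\delta\to0$. The graphs of $\Phi$ are $1$-Lipschitz graphs over the diagonal, so a subsequence converges to a monotone curve $\mathcal C$ of the same kind. For an orbit $x_{i+1}=\Phi(x_i)$, equation \eqref{eq:leap} gives
\[
x_{i+1}=x_{i-1}+1+\delta\sin2\pi x_i+O(\delta^2).
\]
The points $(x_{2i}-i,\,x_{2i+1}-i)$ therefore follow an Euler scheme with step $\delta$ for
\[
\dot x=\sin2\pi y,\qquad\dot y=\sin2\pi x,
\]
and they lie on the graph of $\Phi$ whenever $k$ divides $i$. So $\mathcal C$ is invariant under this flow.

The flow has isolated equilibria and conserves $I=\sin\pi(x+y)\,\sin\pi(x-y)$. Hence $I$ is constant on $\mathcal C$. The components of $\{I\ne0\}$ are bounded, so $I=0$ on $\mathcal C$. Since $\mathcal C$ meets each line $x+y=\mathrm{const}$ only once, it must be a line $y=x+l$ with $l\in\Z$. This is impossible, because the mean of $\Phi-\id$ tends to $1/2$.
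\end{proof}

\section{Solution to the master equation}\label{sec:me}

For $(s,\mu)\in\cG$ define
\[
u(s,\cdot,\mu)=U_s[\nu(s,\mu)].
\]
The path $t\mapsto(t,\sigma_t)$ need not stay in $\cG$, so we cannot differentiate $u$ along it as is done in \cite{GS,May}. We obtain the equation from the linearized problem instead.

\begin{thm}\label{thm:me}
The function $u$ is a classical solution of \eqref{eq:ME} on $\cG$, in the sense of Section~\ref{sec:defs}. The constant in \eqref{eq:taylor} is uniform on $\cG$.
\end{thm}

\begin{proof}
Take $(s,\mu),(s',\mu')\in\cG$, with initial densities $\nu,\nu'$, and put $\Delta=|s'-s|+\|\mu'-\mu\|_{k_1}$. By Theorem~\ref{thm:mfg}, $\|\nu'-\nu\|_{k_0}\le C\Delta$. Let $M=M(s,\nu)$, and let
\[
\dot\sigma=-\dv\big(\mu\nabla_pH(\cdot,\nabla_qu)\big),\qquad\dot U=-H(\cdot,\nabla_qu)-F(\cdot,\mu)
\]
be the time derivatives of $\sigma_t[\nu]$ and $U_t[\nu]$ at $t=s$. Expanding $\sigma_{s'}[\nu']=\mu'$ with the help of \eqref{eq:tame}, we find
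\[
M(\nu'-\nu)=\mu'-\mu-(s'-s)\dot\sigma+O(\Delta^2)\qquad\text{in }H^{m_0}.
\]
By Lemma~\ref{lem:inv}, $M$ is injective and has the right inverse $M^{-1}$. Therefore
\[
\nu'-\nu=M^{-1}\big(\mu'-\mu-(s'-s)\dot\sigma\big)+O(\Delta^2)\qquad\text{in }H^{r+d}.
\]
We insert this in the Taylor expansion of $U_{s'}[\nu']$ in $H^d\subset C(\T^d)$. The result is \eqref{eq:taylor}, with
\[
D_\mu u=D_\nu U_s[\nu]\,M^{-1},\qquad\partial_su=\dot U-D_\mu u[\dot\sigma].
\]
The second identity is the equation in \eqref{eq:ME}. Finally, $\nu(0,\mu)=\mu$ gives $u(0,\cdot,\mu)=g(\cdot,\mu)$.
\end{proof}

\section{Appendix}

\noindent\textbf{Proof of Lemma~\ref{lem:magnus}.}
(i) Take smooth functions $\zeta_0,\zeta_1,\dots$ of $|D|/N$ that vanish on the range of $Q_\lambda$ and equal $1$ off the range of $Q_{2\lambda}$, with $\zeta_{i+1}=1$ near the support of $\zeta_i$. Then $\|[\zeta_i,\Gamma]\|\le CN^{m-1}$ and $[\zeta_i,\Gamma]\approx[\zeta_i,\Gamma]\zeta_{i+1}$. For a solution $\psi$ of norm one that starts in the range of $Q_\lambda$, Duhamel's formula gives
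\[
\sup_\theta\|\zeta_i\psi\|_0\le CN^{m-1}\sup_\theta\|\zeta_{i+1}\psi\|_0+CN^{-J}.
\]
Iterating, we get $\zeta_0\psi\approx0$. The adjoint is a flow of the same kind.

(ii) Consider the equation
\[
\sum_{p\ge0}\frac{(\operatorname{ad}iB)^p}{(p+1)!}\,\partial_\theta B=\Gamma,\qquad B(0)=0,
\]
as an identity of formal series graded by the degree in $\Gamma$. It determines $B=B_1+B_2+\cdots$ recursively. Here $B_1(\theta)=\int_0^\theta\Gamma$, and $B_l$ is a self-adjoint combination of integrals of commutators of length $l$, of order $1-l(1-m)$. Let now $B=B_1+\dots+B_l$. We have
\[
\partial_\theta e^{iB}=i\tilde\Gamma e^{iB},\qquad\tilde\Gamma=\int_0^1e^{itB}(\partial_\theta B)e^{-itB}\,dt .
\]
Expand the integrand in $t$ to order $l$, with integral remainder. The terms of degree at most $l$ add up to $\Gamma$. The others are commutators of length greater than $l$, possibly conjugated by $e^{itB}$, which is bounded on every $H^k$. For large $l$ we thus have $\tilde\Gamma\equiv\Gamma$, and Duhamel's formula concludes the proof. \qed

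\medskip
\noindent\textbf{Proof of Lemma~\ref{lem:sep}.}
Suppose that $B_1,B_2$ are self-adjoint, with spectra at distance $\delta$. Then $\|X\|\le C\delta^{-1}\|B_1X-XB_2\|$. Indeed, take $\varphi$ with $\|\varphi\|_{L^1}\le C/\delta$ and $\int e^{itx}\varphi(t)\,dt=1/x$ for $|x|\ge\delta$. Then
\[
X=\int e^{itB_1}(B_1X-XB_2)e^{-itB_2}\varphi(t)\,dt .
\]
Let $\zeta_i$ be smooth functions of $|D|/N$, equal to $1$ on $I$ and supported in $I'$, with $\zeta_{i+1}=1$ near the support of $\zeta_i$. View $X_i=E\zeta_i$ as a map from the range of $Q$ to the range of $E$. Then
\[
BX_i-X_iQBQ=E[B,\zeta_i]Q\approx X_{i+1}[B,\zeta_i]Q,\qquad\|[B,\zeta_i]\|\le CN^{a-1}.
\]
Hence $\|X_i\|\le CN^{-1}\|X_{i+1}\|+CN^{-J}$, and iteration gives $X_0\approx0$. \qed

\medskip
\noindent\textbf{Proof of Lemma~\ref{lem:circle}.}
This is the local conjugacy theorem of Arnold and Moser \cite{Mos}, preceded by an averaging step as in \cite{Laz}. We include the argument because the bounds must be uniform as $\alpha\to0$. Note that $\alpha$ is comparable to $s$.

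In the coordinate proportional to $\int dy/\varphi$, the map becomes $\id+\alpha_1+O(s^2)$, with $\alpha_1$ a constant comparable to $s$. Suppose that it has the form $\id+\alpha_1+s^i\varphi_i$ with $i\ge2$. Conjugate it by $\id+s^i\eta/\alpha_1$, where $\eta'=\varphi_i-\int\varphi_i$. This gives the same form with $i+1$ in place of $i$, and with $\alpha_1$ changed by $O(s^i)$. Also $|\alpha-\alpha_1|\le Cs^i$. So for any given $K$ and $l$, if $k'$ is large, a bounded conjugation reduces us to $\Phi=\id+\alpha+e$ with $\|e\|_{C^l}\le Cs^{K+1}$.

Put $p=n+2$, $K=2p+k+3$ and $l=3K+2$. Suppose that, for some $\lambda\ge1/\alpha$,
\begin{equation}\label{eq:kam}
\|e\|_{C^0}\le\lambda^{-K},\qquad\|e\|_{C^l}\le\lambda^K .
\end{equation}
For small $s$, this holds initially with $\lambda=1/\alpha$. Interpolation gives $\|e\|_{C^1}\le C\lambda^{1-K}$. Let $e^\lambda$ be the Fourier partial sum of $e$ of degree $\lambda$, and let $\eta$ have mean zero and solve
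\[
\eta(\cdot+\alpha)-\eta=e^\lambda-\int e .
\]
Since $\alpha\in\cD$, we have $\|\eta\|_{C^i}\le C\lambda^{p+i-K}$ for every $i$, and $\|\eta\|_{C^l}\le C\lambda^{p+K}$. The conjugate $\Phi_+=(\id+\eta)^{-1}\circ\Phi\circ(\id+\eta)=\id+\alpha+e_+$ satisfies
\[
e_+-\int e=\big[e\circ(\id+\eta)-e\big]+\big[e-e^\lambda\big]+\big[\eta(\cdot+\alpha)-\eta\circ\Phi_+\big].
\]
Since $\Phi_+$ has rotation number $\alpha$, the function $e_+$ vanishes somewhere, and so $\|e_+\|_{C^0}\le2\|e_+-\int e\|_{C^0}$. The last bracket is at most $\|\eta\|_{C^1}\|e_+\|_{C^0}$ and can be absorbed. Using also the tame estimates for compositions and inverses, we obtain
\[
\|e_+\|_{C^0}\le C\big(\lambda^{p+1-2K}+\lambda^{1-l+K}\big),\qquad\|e_+\|_{C^l}\le C\lambda^{p+K}.
\]
For small $s$, this is \eqref{eq:kam} with $\lambda^{3/2}$ in place of $\lambda$. The successive corrections $\eta$ have a small sum in $C^{k+1}$, so their composition converges in $C^k$ to a conjugacy close to the identity. The conjugacy is unique up to a rotation, and it is $C^\infty$ because $\Phi$ is smooth and $\alpha$ is Diophantine \cite{Yo}. \qed

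\begin{thebibliography}{BGMR21}

\bibitem[AM23]{AM} D.~M. Ambrose and A.~R. M\'esz\'aros. Well-posedness of mean field games master equations involving non-separable local Hamiltonians. \emph{Trans. Amer. Math. Soc.}, 376, 2023.

\bibitem[AS23]{AS} T.~Alazard and C.~Shao. KAM via standard fixed point theorems. arXiv:2312.13971, 2023.

\bibitem[BB13]{BB} M.~Berti and P.~Bolle. Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential. \emph{J. Eur. Math. Soc.}, 15, 2013.

\bibitem[BBM14]{BBM} P.~Baldi, M.~Berti, and R.~Montalto. KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation. \emph{Math. Ann.}, 359, 2014.

\bibitem[BD39]{BD} D.~G. Bourgin and R.~Duffin. The Dirichlet problem for the vibrating string equation. \emph{Bull. Amer. Math. Soc.}, 45, 1939.

\bibitem[BGMR21]{BGMR} D.~Bambusi, B.~Gr\'ebert, A.~Maspero, and D.~Robert. Growth of Sobolev norms for abstract linear Schr\"odinger equations. \emph{J. Eur. Math. Soc.}, 23, 2021.

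\bibitem[CDLL19]{CDLL} P.~Cardaliaguet, F.~Delarue, J.-M. Lasry, and P.-L. Lions. \emph{The Master Equation and the Convergence Problem in Mean Field Games}. Princeton University Press, 2019.

\bibitem[CG15]{CG} P.~Cardaliaguet and P.~J. Graber. Mean field games systems of first order. \emph{ESAIM: COCV}, 21, 2015.

\bibitem[CG20]{CGh} M.~Cirant and D.~Ghilli. Existence and non-existence for time-dependent mean field games with strong aggregation. arXiv:2011.00798, 2020.

\bibitem[CJ20]{CJ} Y.-P. Choi and I.-J. Jeong. On well-posedness and singularity formation for the Euler--Riesz system. arXiv:2009.08648, 2020.

\bibitem[CS22]{CS} P.~Cardaliaguet and P.~E. Souganidis. On first order mean field game systems with a common noise. \emph{Ann. Appl. Probab.}, 32, 2022.

\bibitem[CT17]{CT} M.~Cirant and D.~Tonon. Time-dependent focusing mean-field games: the sub-critical case. arXiv:1704.04014, 2017.

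\bibitem[FGMP18]{FGMP} R.~Feola, F.~Giuliani, R.~Montalto, and M.~Procesi. Reducibility of first order linear operators on tori via Moser's theorem. arXiv:1801.04224, 2018.

\bibitem[GM22]{GM} W.~Gangbo and A.~R. M\'esz\'aros. Global well-posedness of master equations for deterministic displacement convex potential mean field games. \emph{Comm. Pure Appl. Math.}, 75, 2022.

\bibitem[GNP16]{GNP} D.~A. Gomes, L.~Nurbekyan, and M.~Prazeres. One-dimensional stationary mean-field games with local coupling. arXiv:1611.08161, 2016.

\bibitem[GS15]{GS} W.~Gangbo and A.~\'Swi\k{e}ch. Existence of a solution to an equation arising from the theory of mean field games. \emph{J. Differential Equations}, 259, 2015.

\bibitem[GU26]{GU} D.~Gomes and M.~Ucer. Existence and structure for first-order time-dependent mean-field games with local couplings. arXiv:2606.28378, 2026.

\bibitem[HMC06]{HMC} M.~Huang, R.~P. Malham\'e, and P.~E. Caines. Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle. \emph{Commun. Inf. Syst.}, 6, 2006.

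\bibitem[H\"or76]{Ho} L.~H\"ormander. The boundary problems of physical geodesy. \emph{Arch. Rational Mech. Anal.}, 62, 1976.

\bibitem[Joh41]{John} F.~John. The Dirichlet problem for a hyperbolic equation. \emph{Amer. J. Math.}, 63, 1941.

\bibitem[Laz73]{Laz} V.~F. Lazutkin. The existence of caustics for a billiard problem in a convex domain. \emph{Math. USSR Izv.}, 7, 1973.

\bibitem[LL07]{LL} J.-M. Lasry and P.-L. Lions. Mean field games. \emph{Jpn. J. Math.}, 2, 2007.

\bibitem[Mag54]{Mag} W.~Magnus. On the exponential solution of differential equations for a linear operator. \emph{Comm. Pure Appl. Math.}, 7, 1954.

\bibitem[May18]{May} S.~Mayorga. Short time solution to the master equation of a first order mean field game system. arXiv:1811.08964, 2018.

\bibitem[Mos66]{Mos} J.~Moser. A rapidly convergent iteration method and non-linear differential equations, II. \emph{Ann. Scuola Norm. Sup. Pisa}, 20, 1966.

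\bibitem[Mu\~n20]{Mu} S.~Mu\~noz. Classical and weak solutions to local first-order mean field games through elliptic regularity. arXiv:2006.07367, 2020.

\bibitem[MZZ26]{MZZ} C.~Mou, J.~Zhang, and J.~Zhou. Local well-posedness of general mean field game master equations. arXiv:2606.29132, 2026.

\bibitem[Tay81]{Tay} M.~E. Taylor. \emph{Pseudodifferential Operators}. Princeton University Press, 1981.

\bibitem[TY10]{TY} B.~Temple and R.~Young. A Liapunov--Schmidt reduction for time-periodic solutions of the compressible Euler equations. \emph{Methods Appl. Anal.}, 17, 2010.

\bibitem[Yoc84]{Yo} J.-C. Yoccoz. Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 17, 1984.

\end{thebibliography}
\end{document}
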